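\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{exa}[lemma]{Example}

\newcommand{\mr}{\mathrm}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Op}{\mathcal{O}p^{^\mathrm{Zzz...}}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbB}{\mathbb{B}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbG}{\mathbb{G}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbU}{\mathbb{U}}
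\newcommand{\mbV}{\mathbb{V}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mfl}{\mathfrak{l}}
\newcommand{\mfm}{\mathfrak{m}}

\title[Dormant opers and quantum representations]{Dormant opers and the reduction modulo $p$ of quantum representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The number of dormant $\mathrm{PGL}_2$-opers on a general pointed curve in characteristic $p$ equals the dimension of the $\mathrm{SO}(3)$ quantum representation of the mapping class group at a $p$-th root of unity. We show that the moduli space of dormant opers can itself be recovered from this representation. Modulo a prime not dividing $p$, the representation defines a finite cover of the moduli stack of curves in characteristic zero. For every genus, every coloring and every $p\geq 5$, we prove that the inertia group at $p$ splits the representation into lines, which correspond Galois-equivariantly to the dormant opers. Hence the moduli stack of dormant opers is a normalized component of the reduction of that cover, just as Igusa curves are components of reductions of modular curves. We also determine the monodromy on a small polydisc around any $p$-adic curve in terms of the dormant opers on its stable reduction.
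\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and two questions}

A $\mr{PGL}_2$-oper on a curve in characteristic $p$ is {\it dormant} if its $p$-curvature vanishes. Mochizuki \cite{Moc} proved that pointed stable curves with a dormant oper of prescribed radii form a smooth stack, finite and flat over $\Mbar_{g,r}$. Aoyama, Morita and Wakabayashi \cite{AMW} study the one-dimensional cases under the name of {\it dormant modular curves}. Two questions underlie their work.

The first concerns the name. These spaces are regarded as hyperbolic analogues of Igusa curves (cf. \cite{AMW}, \cite{Wak4}). Much of the arithmetic interest of Igusa curves comes from the fact that they are components of the reductions modulo $p$ of modular curves \cite{KM}. Is there a level structure in characteristic zero whose reduction gives dormant opers in the same way?

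The second concerns their enumeration. The number of dormant opers on a general curve satisfies the fusion rules of a two-dimensional TQFT and is given by a Verlinde formula (cf. \cite{Moc}, \cite{LO}, \cite{Jos}, \cite{Wak1}). It equals the dimension of the state space of the $\mr{SO}(3)$ Witten--Reshetikhin--Turaev theory at a $p$-th root of unity. Understanding this link with conformal field theory is singled out in \cite{AMW} as a main goal of the subject. Is the equality of numbers induced by a relation between the objects?

We answer both questions with one construction.

\subsection{The objects under study}

Fix a prime $p\geq 5$ and put $\zeta:=e^{2\pi i/p}$. Fix embeddings of $\overline{\mbQ}$ into $\mbC$ and $\overline{\mbQ}_p$. Let $2g-2+r>0$, and let $\lambda=(\lambda_i)_{i=1}^r$ be a tuple of {\bf colors}, i.e., integers in $[0,\frac{p-3}{2}]$. We write
\[
\Op_{\lambda,g,r}\longrightarrow \Mbar_{g,r}\otimes\overline{\mbF}_p
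\]
for the stack of pointed stable curves with a dormant $\mr{PGL}_2$-oper of radii $\pm(\lambda_i+\frac12)$. This is the level-one stack of \cite{AMW}. We assume that it is nonempty, and denote its degree by $d$.

The $\mr{SO}(3)$ theory, with the $(2\lambda_i+1)$-dimensional representation at the $i$-th point, gives a projective action of the mapping class group $\pi_1(\mcM_{g,r}(\mbC))$ on a free $\mbZ[\zeta,\frac1p]$-module $V_{g,\lambda}$ of rank $d$. Fix a maximal ideal $\mfl$ of this ring, with residue field $\mbF_\mfl$. The lines in $V_{g,\lambda}\otimes\mbF_\mfl$ define a finite \'etale cover of $\mcM_{g,r}\otimes\overline{\mbQ}_p$. Let
\[
\Mbar_{\lambda,g,r}(\mfl)\longrightarrow \Mbar_{g,r}\otimes\overline{\mbZ}_p
\]
be the normalization in this cover. It is built from $V_{g,\lambda}$ in the same way that $X_0(\ell)$ is built from the homology of an elliptic curve.

\subsection{First result: Dormant opers as eigenlines of inertia}

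Let $D\supseteq I$ be the decomposition and inertia groups at the generic point of the special fiber of $\Mbar_{g,r}\otimes\overline{\mbZ}_p$. (If the generic curve has an involution, take them on an \'etale chart.) The quotient $D/I$ acts on the set of dormant opers on the geometric generic curve in characteristic $p$.

\begin{intthm}[cf. Theorem \ref{ThmLines}] \label{ThA}
\begin{itemize}
\item[(i)] The lines of $V_{g,\lambda}\otimes\mbF_\mfl$ fixed by $I$ are in canonical $D$-equivariant bijection with the dormant opers $P$ of the given radii on the geometric generic curve. Denoting them by $L_P$, we have
\[
V_{g,\lambda}\otimes\mbF_\mfl=\bigoplus_P L_P .
\]
\item[(ii)] The special fiber of $\Mbar_{\lambda,g,r}(\mfl)$ has exactly one irreducible component along which the map to $\Mbar_{g,r}$ is generically \'etale. The normalization of this component is $\Op_{\lambda,g,r}$.
\end{itemize}
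\end{intthm}

For $(g,r)=(1,1)$ and $\lambda=0$, this component is the Igusa curve modulo $\pm1$. For $(g,r)=(0,4)$, the theorem realizes every dormant modular curve of level one as a normalized component of the reduction of a modular curve, attached to a subgroup of $\Gamma(2)$ that need not be a congruence subgroup (cf. Section \ref{SSEx}).

\subsection{Second result: Monodromy on small polydiscs}

Theorem \ref{ThA} follows from a statement valid for every curve. Let $K\supseteq\overline{\mbQ}_p$ be a complete algebraically closed nonarchimedean field. Let $m$ be a smooth pointed curve over $K$, with stable reduction $X$. In logarithmic coordinates $t_i$ on $\Mbar_{g,r}$, consider the polydisc
\[
\mbB_m:=\{\,|t_i/t_i(m)-1|\leq |p|^{p/(p-1)}\,\}.
\]
Its reduction is the logarithmic tangent space of $\Mbar_{g,r}$ at $X$. Each cotangent vector $\xi$ is a linear function on that space, and so defines an Artin--Schreier character $\chi_\xi$ of $\pi_1(\mbB_m)$ (cf. Section \ref{SSExp}). The difference of two opers with the same radii is such a cotangent vector.

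\begin{intthm}[cf. Theorem \ref{ThmExp}] \label{ThB}
There is a $\pi_1(\mbB_m)$-stable decomposition
\[
V_{g,\lambda}\otimes\overline{\mbF}_\mfl=\bigoplus_P \mbV_P,
\]
indexed by the dormant opers $P$ on $X$ of the given radii. The group $\pi_1(\mbB_m)$ acts on $\mr{Hom}(\mbV_{P'},\mbV_P)$ by $\chi_{P-P'}$. The dimension of $\mbV_P$ is the length at $P$ of the fiber of $\Op_{\lambda,g,r}$ over $X$.
\end{intthm}

The proof has three steps. A stationary phase argument computes the cohomology of a Kummer sheaf over $\mbB_m$ from critical points modulo $p$. For Heisenberg local systems on configuration spaces, we identify the critical values with opers of nilpotent $p$-curvature. Finally, a specialization theorem compares the radii of these opers at a totally degenerate curve with the eigenvalues of Dehn twists, and this forces the opers to be dormant.

\subsection{Earlier work and remaining questions}

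Besides the enumerative results above, the closest earlier work is that of Bouw and Wewers \cite{BW1}, \cite{BW2}. They relate the bad reduction of Galois covers of curves to indigenous bundles with nonzero nilpotent $p$-curvature on the base curve. Here the opers are dormant, and they live on the fibers of the universal curve. Arithmetic versions of quantum local systems are studied in \cite{BFM} and \cite{Oh}, and the images modulo $\mfl$ are determined for $g\geq3$ in \cite{DGS}. We know of no earlier description of their inertia at $p$ in general genus.

Several ideas are borrowed. Measuring wild ramification by Artin--Schreier sheaves on a tangent space is the method of Abbes and Saito \cite{AS}; for its counterpart in $p$-adic differential equations see \cite{Xia}. The role of critical points in the reduction of Kummer covers appears in \cite{CM}. Homological models for conformal blocks go back to \cite{SV} and \cite{BFS} (see also \cite{God}); we use that of De Renzi and Martel \cite{DM}. The relation between critical points and Miura opers is familiar from the Gaudin model \cite{Fre}, and dormant Miura opers are studied in \cite{Wak3}.

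We treat only $\mr{PGL}_2$ and level one. It remains to be seen whether the higher-level towers of \cite{AMW} arise similarly from roots of unity of order a power of $p$.

\section{Opers and quantum representations}

This section collects the known facts that we need on each side. We also prove a criterion for a nilpotent oper to be dormant (cf. Lemma \ref{LemDorm}).

\subsection{Nilpotent and dormant opers}

Let $X$ be an $r$-pointed stable curve of genus $g$ over an algebraically closed field of characteristic $p$. Let $\Omega$ be its sheaf of logarithmic differentials, and put $N:=3g-3+r$. The $\mr{PGL}_2$-opers on $X$ form a torsor under $H^0(X,\Omega^{\otimes2})$. In a local coordinate $w$, an oper is an operator $\partial_w^2-P(w)$, which we denote by $P$. At a marked point, or on a branch of a node, we have
\[
P=(\rho^2-\tfrac14)\,w^{-2}+\cdots,
\]
and $\pm\rho$ is called the {\bf radius}.

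Two opers with the same radii at the marked points differ by a section of $\Omega^{\otimes2}$ vanishing at those points. Such sections form the logarithmic cotangent space $T^*_X$ of $\Mbar_{g,r}$. We normalize this identification so that, for $Q=Q(w)dw^2\in T_X^*$,
\begin{equation}\label{EqNorm}
\begin{aligned}
\langle Q,\partial/\partial x\rangle&=\mr{Res}_{w=x}Q(w)dw,\\
\langle Q,t_e\partial/\partial t_e\rangle&=\text{the coefficient of $(dw/w)^2$ at $e$}.
\end{aligned}
\end{equation}
Here $x$ is a marked point and $t_e$ is a smoothing parameter of a node $e$. The two signs are compatible: on $\Mbar_{0,4}$, both formulas identify $dx/x$ with $\frac{(x-1)dw^2}{w(w-1)(w-x)}$.

An oper is {\bf nilpotent} if its $p$-curvature $\psi(P)$ has determinant zero. A numbering of the edges of a trivalent graph by colors is {\bf balanced} if the three colors at each vertex satisfy the triangle inequalities and have sum at most $p-2$. The legs always carry the prescribed colors.

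\begin{thm}[{\cite[Introduction and Chapter II]{Moc}, \cite[Chapter 3]{Wak2}; see also \cite{LO}, \cite{Wak4}}] \label{ThmMoc}
\leavevmode
\begin{itemize}
\item[(i)] The assignment $P\mapsto\det\psi(P)$ is a morphism from the affine space of opers to $H^0(X^{(1)},\Omega^{\otimes2})$. The leading coefficient of $\det\psi(P)$ at a marked point or node is $-(\rho^p-\rho)^2$. The stack of nilpotent opers is finite over $\Mbar_{g,r}$.
\item[(ii)] The stack $\Op_{\lambda,g,r}$ is smooth and irreducible. It is finite and flat over $\Mbar_{g,r}$, and \'etale over the totally degenerate curves. Its points over such a curve are the opers with radii $\pm(\nu_e+\frac12)$ at the nodes, where $\nu$ runs through the balanced numberings of the dual graph.
\end{itemize}
\end{thm}

In particular, all radii of a nilpotent oper lie in $\mbF_p$. The next lemma uses the multiplicity $2^N$ of the dormant locus inside the nilpotent locus, which is due to Mochizuki.

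\begin{lemma}\label{LemDorm}
Let $P$ be a nilpotent oper of radii $\pm(\lambda_i+\frac12)$ on the geometric generic curve. Fix a specialization to a totally degenerate curve. Suppose that the specialization of $P$ has radii $\pm(\nu_e+\frac12)$, with $\nu$ balanced. Then $P$ is the unique dormant oper with this specialization.
\end{lemma}

\begin{proof}
Work over the henselian local ring defining the specialization. Consider the finite scheme of nilpotent opers with the given radii at the marked points. By Theorem \ref{ThmMoc}, (i), it is cut out by $N$ equations in an affine $N$-space.

On the closed fiber, the functions $a_e=\rho_e^2$ are coordinates, and they satisfy $a_e(a_e^{(p-1)/2}-1)^2=0$. So the length at the point $\nu$ is at most $2^N$. Hence the points of the generic fiber specializing to $\nu$ have total length at most $2^N$.

By Theorem \ref{ThmMoc}, (ii), one of these points is dormant. There $\det\psi$ vanishes to order at least two, so that point alone has length at least $2^N$. It is therefore the only one.
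\end{proof}

\subsection{The $\mr{SO}(3)$ representations}\label{SSQ}

We use the following standard properties of $V_{g,\lambda}$ (cf. \cite{BHMV}, \cite{GM}, and the summary in \cite[Section 2]{DGS}).
\begin{itemize}
\item[(Q1)] Cutting along disjoint simple closed curves $e$ decomposes $V_{g,\lambda}$ as a direct sum, over the colorings $\nu$ of these curves, of the tensor products of the spaces of the pieces. This is compatible with the mapping class groups of the pieces. A pair of pants has rank one if its colors are balanced, and rank zero otherwise.
\item[(Q2)] The positive loop around the boundary divisor attached to $e$ acts on the summand $\nu$ by $q^{\nu_e(\nu_e+1)}$, up to a common scalar. Here $q=\zeta^{\pm2}$, the sign being fixed by orientation conventions.
\item[(Q3)] A marked point of color $0$ may be forgotten.
\end{itemize}

\begin{lemma}\label{LemComb}
\begin{itemize}
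\item[(i)] Put $a_*:=\lfloor\frac{p-1}{4}\rfloor$. The triple $(a_*,a_*,a)$ is balanced for every color $a$.
\item[(ii)] In a connected trivalent graph of genus at least $2$, with one leg of color $0$, every edge receives every color in some balanced numbering.
\item[(iii)] Let $\epsilon=\pm1$ and $c\in\mbF_p$. Suppose that $\epsilon(x^2+c)$ is a square, possibly zero, for all $x\in\mbF_p^\times$. Then $c=0$ and $\epsilon$ is a square in $\mbF_p$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion (i) follows from $\frac{p-3}{2}\leq 2a_*\leq\frac{p-1}{2}$.

For (ii), erase the leg and put $a$ on the given edge. If that edge is a loop, put $0$ on the adjacent edge. Put $a_*$ everywhere else.

For (iii), suppose $c\neq0$. The sum of the Legendre symbols of $\epsilon(x^2+c)$ over $x\in\mbF_p$ equals $-(\frac{\epsilon}{p})$. The hypothesis makes it at least $p-4$. This is impossible for $p\geq7$, and also for $p=5$, where $(\frac{\epsilon}{5})=1$.
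\end{proof}

\section{Local systems on small polydiscs}

In this section we define the exponents of a local system at a $p$-adic point. We show that they are compatible with specialization (cf. Proposition \ref{PropSp}), and we compute them for the cohomology of a Kummer sheaf (cf. Proposition \ref{PropPhase}).

Put $\Lambda:=\overline{\mbF}_\mfl$ and $\varpi:=\zeta-1\in\overline{\mbZ}_p$. Let $\chi:\mu_p\to\Lambda^\times$ be the character for which the Kummer sheaf $\mcL(a)$ of a function $a$ has monodromy $q$ around a simple zero.

\subsection{Exponents}\label{SSExp}

A {\bf chart} is an irreducible affine scheme $S$, \'etale over $\Mbar_{g,r}\otimes\overline{\mbZ}_p$, with irreducible special fiber $S_0$, together with \'etale coordinates $t_1,\dots,t_N$ such that the boundary is $\{t_1\cdots t_N=0\}$. Some $t_i$ may be units. Let $S^\circ$ be the complement of the boundary in the generic fiber.

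A {\bf point} is an element $m\in S(\mcO_K)$ lying generically in $S^\circ$, with $K$ as in the Introduction. Let $k$ be the residue field of $K$, and $\overline m\in S_0(k)$ the reduction. The forms $d\log t_i$ identify $T^*_{\overline m}$ with $k^N$. We parametrize $\mbB_m$ by
\[
t_i=t_i(m)\exp(p\varpi v_i),\qquad |v_i|\leq1 .
\]
For $\xi\in k^N$ with a lift $\widetilde\xi\in\mcO_K^N$, put $e_\xi:=\exp(\varpi\langle\widetilde\xi,v\rangle)\in K[\![v]\!]$. Then $e_\xi^p$ is a unit on $\mbB_m$. Let $\kappa_\xi:\pi_1(\mbB_m)\to\mu_p$ be its Kummer character, and put $\chi_\xi:=\chi\circ\kappa_\xi$.

For any integral function $h$, the equation
\begin{equation}\label{EqAS}
(1+\varpi y)^p=1+p\varpi h
\end{equation}
defines, after division by $p\varpi$, an \'etale cover with reduction $y-y^p=\overline h$. Hence $\kappa_\xi$ depends only on $\xi$, and $\xi\mapsto\kappa_\xi$ is an injective homomorphism. If $a$ is a unit times a monomial in the $t_i$, then the Kummer character of $a$ restricts to $\kappa_{d\log a}$. A change of coordinates induces an automorphism of the polydisc with linear reduction, so these notions do not depend on the chart.

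\begin{defi}
A projective $\Lambda$-local system $\mbU$ on $S^\circ$ {\bf has exponents $\xi_1,\dots,\xi_d$ at $m$} if its restriction to $\mbB_m$ is the projectivization of $\bigoplus_j\chi_{\xi_j}$.
\end{defi}

Exponents are determined up to order and a common translation. They may therefore be taken in a torsor under $T^*_{\overline m}$, such as the space of opers of fixed radii.

Let $F$ be the function field of $S$, valued by the generic point of $S_0$. Denote by $\gamma$ the tautological point with values in the completion of $\overline F$. The map $\mbB_\gamma\to S$ has constant reduction, so it lifts to the strict henselization at that generic point. Thus $\pi_1(\mbB_\gamma)$ maps into $I$. The group $I$ is pro-$p$, since the value group of $F$ is divisible.

The group $D$ acts on $\mbB_\gamma$ over $S$. If $\mbU$ has exponents at $\gamma$, then transport of structure gives:
\begin{equation}\label{EqTransport}
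\begin{minipage}{0.82\textwidth}
each $\sigma\in D$ permutes the eigenspaces of $\pi_1(\mbB_\gamma)$, and sends a pair of eigenspaces whose exponents differ by $\xi$ to a pair whose exponents differ by $\sigma(\xi)$.
\end{minipage}
\end{equation}

\subsection{Specialization of exponents}

Let $O^+$ be the integral closure of $\Gamma(S_0,\mcO)$ in the residue field of $\gamma$. A {\bf specialization at $\overline m$} is a homomorphism $\mr{sp}:O^+\to k$ extending $\overline m$.

\begin{prop}\label{PropSp}
Suppose that $\mbU$ has exponents $\xi_1,\dots,\xi_d\in(O^+)^N$ at $\gamma$. Then, for every point $m$ and every specialization $\mr{sp}$ at $\overline m$, it has exponents $\mr{sp}(\xi_1),\dots,\mr{sp}(\xi_d)$ at $m$.
\end{prop}

\begin{proof}
Any two specializations at $\overline m$ are conjugate under $D$, because $S_0$ is normal. By \eqref{EqTransport}, it suffices to treat one of them.

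Let $\Gamma$ be the finite monodromy group of $\mbU$, and $\mathcal T\to S^\circ$ the corresponding Galois cover. Let $A$ be the finite group generated by the differences $\xi_j-\xi_{j'}$. The monodromy at $\gamma$ factors as
\[
\pi_1(\mbB_\gamma)\twoheadrightarrow\mr{Hom}(A,\mu_p)\overset{\iota}{\hookrightarrow}\Gamma .
\]

Choose a complete discrete valuation ring $\mcO_0\subseteq\mcO_K$ with residue field $k$, containing $\zeta$, over which $S$ and $\mathcal T$ are defined. Write $K_0$ for its fraction field and $\varpi_0$ for a uniformizer. Let $(R,\mfm)$ be the completed local ring of $S_{\mcO_0}$ at $\overline m$, and put $R^\circ:=R[1/pt_1\cdots t_N]$. Enlarging $K_0$, we may assume that it is the field of constants of each component of $\mathcal T_{R^\circ}$.

The point $m$ factors through $R$. After extending its field, so does $\gamma$, by means of the $\varpi_0$-adic valuation. We let $\mr{sp}$ be the specialization induced by the henselian local ring $R/\varpi_0$.

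Put $\theta_i:=p\,t_i\partial/\partial t_i$. At either point, the Taylor expansion of a function $\phi$ is
\begin{equation}\label{EqTaylor}
\sum_\alpha\frac{(\varpi v)^\alpha}{\alpha!}\,(\theta^\alpha\phi)\big|_{v=0},
\end{equation}
and $\theta_i$ becomes $\varpi^{-1}\partial/\partial v_i$. This formula maps both polydiscs to $\mr{Spec}\,R^\circ$.

Let $\mcE$ be the integral closure of $R[1/p]$ in $\mathcal T_{R^\circ}$. By Abhyankar's lemma, the $\theta_i$ act on $\mcE$. Let $E$ be the local system of solutions of $\mcE$ on $\mr{Spec}\,R^\circ$. Its fiber at a point is the $K_0$-span of the Taylor expansion maps at the points of $\mathcal T$ above it. This is the regular representation of $\Gamma$.

\smallskip
{\it Step 1: a stable lattice.}
At a point above $\gamma$, each $\phi\in\mcE$ expands as $\sum_{\xi\in A}a_\xi e_\xi$, where the terms are its isotypic components and the $a_\xi$ are analytic on $\mbB_\gamma$. The $a_\xi$ are algebraic over the ring of overconvergent functions. They are therefore overconvergent, since that ring is algebraically closed in the Tate algebra \cite{BDR}. As $1\leq|n!/\varpi^n|\leq pn$ for $n\geq1$, the values of the $\theta^\alpha\phi$ above $\gamma$ are bounded.

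An element of $\mcE$ is integral over $R$ exactly when its values above $\gamma$ are integral. Hence
\[
\mcE^+:=\{\phi\in\mcE\mid\theta^\alpha\phi\text{ is integral over $R$ for all $\alpha$}\}
\]
is a finite $R$-module, stable under the $\theta_i$, with $\mcE^+[1/p]=\mcE$.

\smallskip
{\it Step 2: decomposition.}
Since $p\in\mfm^2$, we have $\theta_i(\mfm^j)\subseteq\mfm^{j+1}$. So the commuting operators $\theta_i$ act on each finite length module $\mcE^+/\mfm^j\mcE^+$, and they act $\mr{gr}_\mfm R$-linearly on $\mr{gr}_\mfm\mcE^+$. The primary decompositions of these modules give a finite direct sum
\[
\mcE^+=\bigoplus_{\xi\in k^N}\mcE^+_\xi .
\]
The summands are $R$-submodules by the Leibniz rule. Choose lifts $\widetilde\xi\in\mcO_0^N$. There is an integer $n_0$ such that
\begin{equation}\label{EqDecay}
(\theta-\widetilde\xi)^\alpha\,\mcE_\xi^+\subseteq\mfm^{\lfloor|\alpha|/n_0\rfloor}\mcE_\xi^+\quad\text{for all }\alpha.
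\end{equation}
The decomposition is horizontal, so it corresponds to a decomposition $E=\bigoplus E_\xi$ of local systems.

\smallskip
{\it Step 3: the point $m$.}
By \eqref{EqTaylor} and \eqref{EqDecay}, the expansions of elements of $\mcE_\xi^+$ above $m$ lie in $e_\xi K\langle v\rangle$. Thus $\pi_1(\mbB_m)$ acts on $E_\xi$ by $\kappa_\xi$.

\smallskip
{\it Step 4: the point $\gamma$.}
Suppose that $\kappa_{\xi'}$, with $\xi'\in A$, occurs in $E_\xi$. We claim that $\mr{sp}(\xi')=\xi$.

There is a nonzero solution $\phi\mapsto e_{\xi'}\,a(\phi)$ of $\mcE_\xi^+$ with each $a(\phi)$ overconvergent. For $b>1$ close to $1$, consider the submultiplicative norm
\[
\|a\|:=\sup_\alpha|(\theta^\alpha a)(0)|\,b^{|\alpha|}.
\]
It is bounded on $a(\mcE_\xi^+)$. Each $\theta_i$ has operator norm less than $1$, and each element of $R$ differs from its value at $\gamma$ by an element of norm less than $1$.

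Fix $i$, and write $c$ and $c'$ for the $i$-th coordinates of $\xi$ and $\xi'$. The operator $\theta_i$ is $R$-linear modulo $\varpi_0$. By \eqref{EqDecay} and the Cayley--Hamilton theorem, there is a monic $h\in R[T]$, congruent modulo $\mfm$ to a power of $T-c$, such that $h(\theta_i)\mcE_\xi^+\subseteq\varpi_0\mcE_\xi^+$. Thus the operator $h(\theta_i+\widetilde{c'})$ maps $a(\mcE_\xi^+)$ into $\varpi_0\,a(\mcE_\xi^+)$.

If $c'$ were not a root of $h$ modulo $\varpi_0$, this operator would be a unit plus an operator of norm less than $1$, hence an isometry. That is impossible, because $a(\mcE_\xi^+)$ is bounded and nonzero. So $c'$ is a root, and $\mr{sp}(c')=c$.

\smallskip
By Steps 3 and 4, $\pi_1(\mbB_m)$ acts by $\kappa_{\mr{sp}(\xi')}$ on the $\xi'$-eigenspace of $\mr{Hom}(A,\mu_p)$ in $E$. Since $E$ is a faithful representation of $\Gamma$, the monodromy at $m$ is the composite of $\iota$ with $\sigma\mapsto(\xi'\mapsto\kappa_{\mr{sp}(\xi')}(\sigma))$. The proposition follows.
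\end{proof}

\subsection{Stationary phase}

Let $S$ be a chart not meeting the boundary. Let $f:\overline Y\to S$ be smooth and proper, and let $Y$ be the complement of a relative normal crossing divisor $\Delta$. Let $s$ be a rational function which is locally, up to a $p$-th power, a unit times a monomial in the equations of $\Delta$.

A point of $\overline Y_{\overline m}$ is {\bf critical} if the image of $d\log s$ in $\Omega^1_{\overline Y/S}(\log\Delta)$ vanishes there. At such a point $d\log s=f^*\xi$ for some $\xi\in T^*_{\overline m}$, which we call a {\bf critical value}. The critical locus is proper, so $\xi$ is constant on each of its connected components.

\begin{prop}\label{PropPhase}
The restriction to $\mbB_m$ of $R^i(f|_Y)_!\mcL(s)$ is a direct sum of characters $\chi_\xi$, where each $\xi$ is a critical value of $s$ at $\overline m$.
\end{prop}

\begin{proof}
Let $\mcF$ be the extension of $\mcL(s)$ by zero, and $\mcF_m$ its restriction to the fiber over $m$. We write $\Psi$ for nearby cycles, and use their compatibility with formal completion (\cite{Ber}, \cite[Section 3.5]{Hub}).

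We first show that $\Psi(\mcF_m)$ vanishes at a noncritical point. \'Etale locally there, we may replace the fiber by $\mbA^a\times\mbG_m^b$, and $s$ by a monomial in which some coordinate $y_1$ has exponent $c$ prime to $p$. Indeed, if a boundary coordinate has such an exponent, it absorbs the unit factor. Otherwise $s$ is a unit up to a $p$-th power, and that unit can be taken as a coordinate.

Let $\mbG_m$, with coordinate $\tau$, act by scaling $y_1$. The pull-back of $\mcF_m$ by the action map is $\mcL(\tau^c)\boxtimes\mcF_m$. The $p$-th power map of $\mbG_m$ is finite, and radicial on the special fiber. Hence the nearby cycles of
\[
([p]\times1)_*\mr{pr}^*\mcF_m=\bigoplus_{j\in\mbF_p}\mcL(\tau^j)\boxtimes\mcF_m
\]
coincide with those of the summand $j=0$. So the summand $j=c$ has no nearby cycles. As the action map is smooth and surjective, $\Psi(\mcF_m)$ vanishes.

Now pull the family back to $\mr{Spf}\,\mcO_K\langle v\rangle$. Its special fiber is $\overline Y_{\overline m}\times\mbA^N$. Locally on $\overline Y$, choose \'etale coordinates $(t,y)$ adapted to $\Delta$. Keeping $y$ constant identifies the formal family with a product, and then
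\[
s=s|_{v=0}\cdot(1+p\varpi h),\qquad\overline h=\sum_i v_i\,t_i\frac{\partial\log s}{\partial t_i}.
\]
By \eqref{EqAS} and smooth base change, we have locally
\begin{equation}\label{EqLocal}
\Psi(\mcF)\cong\mr{pr}^*\Psi(\mcF_m)\otimes\mr{AS}(\overline h),
\end{equation}
where $\mr{AS}$ denotes the Artin--Schreier sheaf.

Let $C$ be a reduced connected component of the critical locus, with critical value $\xi$. On $C\times\mbA^N$ we have $\overline h=\langle\xi,v\rangle$. So $\Psi(\mcF)\otimes\mr{AS}(-\langle\xi,v\rangle)$ is pulled back from $C$, locally on $C$. This then holds globally, because $\mbA^N$ is acyclic.

Put $\mathcal K:=Rf_*\mcF|_{\mbB_m}$. By proper base change,
\[
\Psi(\mathcal K)\cong\bigoplus_C R\Gamma(C,\Psi(\mcF_m))\otimes\mr{AS}(\langle\xi,v\rangle).
\]
Consider the adjunction map to $\mathcal K$ from the pull-back of this complex to $\mbB_m$. Both sides have locally constant cohomology sheaves. By \eqref{EqLocal}, the map is an isomorphism at $v=0$. Since $\mbB_m$ is connected, it is an isomorphism.
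\end{proof}

\section{Heisenberg local systems and nilpotent opers}

Fix a genus $G>p$, and write $V_G$ for the quantum representation in genus $G$, viewed on $\mcM_{G,1}$. The aim of this section is to show that its exponents at $\gamma$ exist and are, up to a sign, nilpotent opers (cf. Proposition \ref{PropNilp}).

\subsection{The homological model}

Let $\Sigma$ be a surface of genus $G$ with one boundary component. Let $\mr{He}$ be the Heisenberg group of exponent $p$, a central extension of $H_1(\Sigma,\mbF_p)$ by $\mbF_p$. For $n\geq1$, the braid group of $n$ points on $\Sigma$ surjects onto $\mr{He}$. This map lifts the total homology class and sends half-twists to a generator of the center (cf. \cite{BPS}, \cite{DM}).

The Schr\"odinger representation of $\mr{He}$ then gives an irreducible local system $\mcH$ of rank $p^G$ on the configuration space. Its isomorphism class is invariant under the mapping class group, which therefore acts projectively on its cohomology. We take the central character used in \cite{DM}. A positive full twist of two points then acts by $\zeta^{\pm4}$, which we write as
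\begin{equation}\label{EqEps}
q^{2\epsilon},\qquad\epsilon=\pm1 .
\end{equation}
The sign $\epsilon$ depends only on orientation conventions, and in particular not on $p$. We shall see in Lemma \ref{LemRadii} that $\epsilon=1$.

For $\varphi$ in the Torelli group, let $M_\varphi$ be the homology sphere obtained by regluing the standard Heegaard splitting of $S^3$ along $\varphi$. We need the following results.

\begin{thm}\label{ThmTop}
Let $L_G$ be Lyubashenko's projective representation of the mapping class group of $\Sigma$ on the $G$-th tensor power of the small quantum group $\mathfrak u_\zeta(\mathfrak{sl}_2)$.
\begin{itemize}
\item[(i)] {\rm(\cite{KL}, \cite{BHMV})} The cocycles of $L_G$ and $V_G$ are inflated from $\mr{Sp}_{2G}(\mbZ)$. On the Torelli group, the Hennings invariant of $M_\varphi$ is a matrix coefficient of $L_G$, and its $\mr{SO}(3)$ invariant is a matrix coefficient of $V_G$. A nonseparating Dehn twist acts on $L_G$ through the ribbon element, with eigenvalues $\zeta^{\pm2a(a+1)}$ for $a\in\mbF_p$ and a fixed sign.
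\item[(ii)] {\rm(\cite[Theorem 1.1]{CKS})} These two invariants agree on integral homology spheres.
\item[(iii)] {\rm(\cite{DM})} Let $\partial^-$ be a closed arc in $\partial\Sigma$. Then $L_G$ is a subrepresentation of the direct sum over $n\geq0$ of the Borel--Moore homology groups $H_n^{\mr{BM}}(\mr{Conf}_n(\Sigma\setminus\partial^-),\mcH\otimes\mr{sgn})$ of the unordered configuration spaces.
\item[(iv)] {\rm(\cite{LW})} A Galois conjugate of $V_G$ has dense image in the projective unitary group.
\end{itemize}
\end{thm}

\begin{lemma}\label{LemModel}
There are an integer $n\geq2$ and a nonzero algebraic representation $W$ of $\mr{Sp}_{2G}$ with the following property. The projective representation $V_G\otimes W$ is a subquotient of the compactly supported cohomology of $\mcH$ on the space of $n$ distinct ordered points in the interior of $\Sigma$.
\end{lemma}

\begin{proof}
We work over $\overline{\mbQ}$. The Torelli group is normal and acts on $V_G$ by non-scalar operators, so it acts irreducibly by (iv). By (i) and (ii), the restrictions of $V_G$ and $L_G$ to it share a nonzero matrix coefficient. Hence the first is a subquotient of the second. By Clifford theory, $L_G$ has an irreducible subquotient $V_G\otimes W$, with $W$ a projective representation of $\mr{Sp}_{2G}(\mbZ)$.

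After rescaling, a nonseparating twist has all the eigenvalues $q^{x^2}$, $x\in\mbF_p^\times$, on $V_G$. On $L_G$ it has only the eigenvalues $q^{\pm x^2}$, $x\in\mbF_p$, for a fixed sign. Lemma \ref{LemComb}, (iii), shows that it has a single eigenvalue on $W$. So transvections act unipotently on $\mr{End}(W)$.

By \cite[Section 16]{BMS}, $\mr{End}(W)$ agrees with an algebraic representation on a subgroup of finite index. A unipotent operator is determined by any nonzero power of it. Hence the two agree on transvections, and so everywhere. Since $\mr{Sp}_{2G}$ is simply connected, $W$ is algebraic.

Take conjugate duals in (iii). This replaces Borel--Moore homology by $H_c^*$, and it preserves $V_G$ and $\mcH$, which carry invariant nondegenerate Hermitian forms. Stratify the configuration space by the number of points on the boundary. Each stratum is a configuration space of the interior times an open cell. Hence the irreducible representation $V_G\otimes W$ occurs in $H^*_c$ for some number $n$ of interior points. Passing to ordered points enlarges the cohomology and removes the sign character.

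The case $n=0$ is excluded, because the projective action then has finite image. For $n=1$, take a separating curve that cuts off genus $p$. The monodromy of $\mcH$ along it is the $p$-th power of a central element, hence trivial. The twist about this curve therefore lifts to $\mcH$ so as to act trivially on $H^*_c$ of an annular neighborhood and of its complement. It thus has a single eigenvalue on $H^*_c$. On $V_G$ it has at least two, by (Q2). So $n\geq2$.
\end{proof}

\subsection{Reduction to a Kummer sheaf}

Fix such an $n$. Let $(\mathcal X,z)$ be the curve over the strict henselization of $\mcM_{G,1}\otimes\overline{\mbZ}_p$ at the generic point of the special fiber. Its geometric special fiber $X$ is ordinary, so $\pi_1(X)$ has maximal elementary abelian $p$-quotient $(\mbZ/p)^G$. Summing over the $n$ factors gives a finite \'etale cover $\mathcal Z\to\mathcal X^n$ with this group.

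Let $Z$ be the geometric special fiber of $\mathcal Z$. Since $n\geq2$, each projection $\mr{pr}_i:Z\to X$ has connected fibers. Thus
\begin{equation}\label{EqConn}
\mr{pr}_{i*}\mcO_Z=\mcO_X .
\end{equation}
Let $\overline Y$ be the pull-back of $\mathcal Z$ to the fiber of $\Mbar_{G,1+n}\to\Mbar_{G,1}$ over $(\mathcal X,z)$. It is smooth and proper. Let $Y\subseteq\overline Y$ be the locus where $z,x_1,\dots,x_n$ are distinct. Its complement is a relative normal crossing divisor.

The kernel of $H_1(\mathcal X_{\overline F},\mbF_p)\to(\mbZ/p)^G$ is Lagrangian, because $H^2(X,\mbZ/p)=0$. Its preimage in $\mr{He}$ is elementary abelian. The Schr\"odinger representation is induced from any of the $p^G$ characters of this subgroup that extend the central character.

We write these characters as $\mcL(s^\epsilon)$, with $s\in H^1(Y_{\overline F},\mu_p)$. So $\mcH$ is the direct image of $\mcL(s^\epsilon)$. The $p^G$ classes $s$ are symmetric in the $x_i$, and the covering group permutes them simply transitively.

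Represent $s$ by a rational function that is a unit at the generic point of $Z$. By \eqref{EqEps}, it is locally of the form
\begin{equation}\label{EqShape}
\text{(unit)}\cdot\prod_{i<j}(x_i-x_j)^2\prod_i(x_i-z)^{c}
\end{equation}
up to a $p$-th power, for some integer $c$. Let $\eta_s=\sum_i\eta_i\,dx_i$ be the form $d\log s$ on $Z$. It depends only on the class $s$.

Let $\vartheta$ be a theta characteristic of $X$. In a local coordinate $w$, we write a rational connection on $\vartheta^{-1}$ as $\partial_w-u(w)$.

\begin{lemma}\label{LemMiura}
There is a family of rational connections $\partial_w-u$ on $\vartheta^{-1}$, parametrized by $Z$, with the following properties.
\begin{itemize}
\item[(a)] Each member has a nonzero rational horizontal section. It is regular away from the $x_i$ and $z$, and has at most simple poles.
\item[(b)] When the points are distinct, $u=(w-x_i)^{-1}+\frac12\eta_i+O(w-x_i)$ near $x_i$.
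\end{itemize}
Moreover, the $p^G$ forms $\eta_s$ are pairwise distinct.
\end{lemma}

\begin{proof}
Consider the map $X^n\to\mr{Jac}(X)$ given by $\vartheta^{-1}((n+G-1)z-\sum_i x_i)$. The cover $Z$ is the pull-back of the Verschiebung along it. A point of $Z$ thus gives a Frobenius descent of this line bundle, and hence a connection $\partial_w-u_0$ as in (a), with residue $1$ at each $x_i$. Write
\[
u_0=(w-x_i)^{-1}+\beta_i+O(w-x_i).
\]
Then $\beta:=\sum_i\beta_i\,dx_i$ is a well-defined symmetric rational form on $Z$.

By \eqref{EqShape}, the $dx_i$-component of $\eta_s-2\beta$ is a section of $\mr{pr}_i^*\omega_X(z)$. By \eqref{EqConn}, it comes from $H^0(X,\omega_X(z))=H^0(X,\omega_X)$. Using symmetry, we get
\begin{equation}\label{EqEta}
\eta_s=2\beta+\sum_i\mr{pr}_i^*\varphi,\qquad\varphi\in H^0(X,\omega_X).
\end{equation}
Put $u:=u_0+\varphi/2$. This satisfies (b). To obtain (a), it suffices to show that $\varphi$ is a logarithmic derivative.

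By Cartier's criterion, $h\,dw$ is a logarithmic derivative exactly when the additive expression $\wp(h):=\partial_w^{p-1}h+h^p$ vanishes. Fix general $x_2,\dots,x_n$, and regard everything as a function of $x=x_1$. Since $\wp(\eta_1)=0$, it remains to prove $\wp(2\beta_1)=0$.

By \eqref{EqConn} and symmetry, $\partial u_0/\partial x_i=B(w,x_i)$ for a bidifferential $B$ on $X\times X$. The form $\beta$ is closed by \eqref{EqEta}, so
\[
B(x_1,x_2)=\partial\beta_1/\partial x_2=\partial\beta_2/\partial x_1=B(x_2,x_1).
\]
Formally locally, $u_0=\partial_w\log\bigl((w-x)\,e(w,x)\bigr)$ for a unit $e$. Put
\[
h(w,x):=\partial_w\log\frac{e(w,x)}{e(x,w)} .
\]
The symmetry of $B$ gives $\partial_xh=0$. As $\wp(h)=0$ in the variable $w$, it follows that $\wp(h(x,x))=0$. Finally,
\[
2\beta_1=h(x,x)+\frac{d}{dx}\log e(x,x),
\]
so $\wp(2\beta_1)=0$.

A nontrivial covering transformation changes the Frobenius descent. It therefore adds to $u_0$ a fixed nonzero holomorphic form $\varphi'$. By \eqref{EqEta}, it adds $2\sum_i\mr{pr}_i^*\varphi'\neq0$ to $\eta_s$. This proves the last assertion.
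\end{proof}

The group $I$ permutes the $p^G$ classes $s$, since it preserves the isomorphism class of $\mcH$. It acts trivially on $Z$, so it preserves each $\eta_s$. By the lemma, it fixes each $s$.

Since $Y$ has a point over the strict henselization, the class $s$ descends to its fraction field. We may therefore spread out $\overline Y$ and $s$ over a chart $S$. The total space is smooth over $\overline{\mbZ}_p$ with irreducible special fiber. After scaling $s$ by a constant, we are in the situation of Proposition \ref{PropPhase}.

\subsection{Critical values and opers}

\begin{lemma}\label{LemWard}
There is an oper $P_0$ on $(X,z)$ such that $P_0+\xi$ is nilpotent for every critical value $\xi$ of $s$ at $X$.
\end{lemma}

\begin{proof}
The total space $\overline Y$ is \'etale over $\Mbar_{G,1+n}$. So the value of the absolute form $d\log s$ at a point $y$ above $X$ is a quadratic differential. Let $Q_y$ be its restriction to $X$. It is regular away from the $x_i$ and $z$. When the points are distinct, it has at most simple poles, and its residue at $x_i$ is $\eta_i$ by \eqref{EqNorm}.

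Let $P_y:=\partial_wu+u^2$ be the Miura transform of the connection in Lemma \ref{LemMiura}. The operator $\partial_w^2-P_y$ has a nonzero rational solution by (a), so its $p$-curvature is nilpotent. By (b), when the points are distinct, $P_y$ has at most a simple pole at $x_i$, with residue $\eta_i$.

Fix $w\in X\setminus\{z\}$. The function $y\mapsto P_y(w)-Q_y(w)$ is regular wherever all $x_i\neq w$. View it as a rational function on the smooth variety $Z$. It has no pole along the divisors $x_i=w$, because the residues agree. Since $Z$ is proper and connected, it is constant.

Hence $P_0:=P_y-Q_y$ does not depend on $y$. It is regular away from $z$ and has at most a double pole at $z$, so it is an oper on $(X,z)$. At a critical point $y$ with value $\xi$ we have $Q_y=\xi$, and therefore $P_0+\xi=P_y$.
\end{proof}

\begin{prop}\label{PropNilp}
There are nilpotent opers $P_j$ on $(X,z)$, all with the same radius at $z$, such that $V_G\otimes\Lambda$ has exponents $\epsilon(P_j-P_1)$ at $\gamma$.
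\end{prop}

\begin{proof}
The local system $\mcH$ remains irreducible over $\Lambda$. So the projective action on its cohomology is intrinsic, and over $S$ it is the projectivization of $R^\bullet(f|_Y)_!\mcL(s^\epsilon)$. By Lemma \ref{LemModel}, the constituents of the reduction of $V_G\otimes W$ occur in this cohomology.

The reduction of $W$ is trivialized by an abelian level structure prime to $p$, so it is constant on $\mbB_\gamma$. The group $\pi_1(\mbB_\gamma)$ acts through the pro-$p$ group $I$, hence semisimply. The assertion now follows from Proposition \ref{PropPhase} and Lemma \ref{LemWard}.
\end{proof}

\section{Reduction of the quantum representations}

We now compare the opers of Proposition \ref{PropNilp} with Dehn twists at the boundary, and deduce the main theorems (cf. Theorems \ref{ThmExp} and \ref{ThmLines}).

\subsection{Radii and Dehn twists}\label{SSRadii}

Suppose that $r\geq1$. From now on, $X$ denotes the geometric generic curve of type $(g,r)$ in characteristic $p$. Let $X_\infty$ be a totally degenerate curve of the same type.

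Choose a totally degenerate curve $X'$ of large genus with $r+1$ marked points, no two on the same component. Gluing along $r$ points gives stable curves $X\cup X'$ and $X_\infty\cup X'$ of type $(G,1)$, with $G>p$. Take a chart $S$ of $\Mbar_{G,1}$ around $X_\infty\cup X'$ whose coordinates are the smoothing parameters $t_e$.

Choose successive specializations from the generic point of $S_0$ to $X\cup X'$, and from there to $X_\infty\cup X'$. By Theorem \ref{ThmMoc}, (i), the opers $P_j$ specialize to nilpotent opers $P_j'$ and $P_j''$ on these two curves. By Proposition \ref{PropSp}, their differences, multiplied by $\epsilon$, are the exponents of $V_G\otimes\Lambda$ at all points with these reductions.

\begin{lemma}\label{LemRadii}
\begin{itemize}
\item[(i)] We have $\epsilon=1$. The opers $P_j''$ have radii $\pm(\nu_e+\frac12)$, where $\nu$ runs exactly once through the balanced numberings of the dual graph of $X_\infty\cup X'$ with color $0$ on the leg.
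\item[(ii)] Let $\mu$ assign $\lambda_i$ to the $i$-th gluing node of $X\cup X'$, and $a_*$ to each node of $X'$. Consider those $P_j'$ whose radii at the nodes are $\pm(\mu_e+\frac12)$. Their restrictions to $X$ are the exponents of $V_{g,\lambda}\otimes\Lambda$ at $\gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $J$ be the set of nodes of either curve. The stratum $\{t_e=0\mid e\in J\}$ is a single point for $X_\infty\cup X'$. For $X\cup X'$ it is, \'etale locally, a chart of $\Mbar_{g,r}$. Let $m'$ be the tautological point of the stratum. Let $m$ be obtained from $m'$ by giving the $t_e$, $e\in J$, nonzero values of small absolute value. Then $\mbB_m=\mbB_{m'}\times\mbB''$, where $\mbB''$ is the polydisc in these $t_e$.

By (Q2) and Abhyankar's lemma, the projective local system extends across the stratum in characteristic zero after adjoining the $t_e^{1/p}$. A finite \'etale cover of the product of $\mbB_{m'}$ with a polydisc becomes, after shrinking that polydisc, the pull-back of its restriction to the center.

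So if the $|t_e(m)|$ are small enough, the monodromy on $\mbB_m$ factors through $\pi_1(\mbB_{m'})\times\mu_p^J$ and is described by (Q1) and (Q2). In particular, $\pi_1(\mbB'')$ acts on the summand $\nu$ with exponent $\sum_{e\in J}\nu_e(\nu_e+1)\,d\log t_e$.

Compare this with the exponents given by the opers, using \eqref{EqNorm}. We find constants $c_e$ such that the opers belonging to the summand $\nu$ are exactly those whose radii satisfy
\[
\epsilon\rho_e^2=(\nu_e+\tfrac12)^2+c_e\qquad(e\in J).
\]
The radii lie in $\mbF_p$, hence so does $c_e$. By Lemma \ref{LemComb}, (ii), $(\nu_e+\frac12)^2$ takes every nonzero square value. By Lemma \ref{LemComb}, (iii), $c_e=0$ and $\epsilon$ is a square modulo $p$. Since $\epsilon$ does not depend on $p$, the case $p=7$ gives $\epsilon=1$.

For $X_\infty\cup X'$, the nonzero summands have rank one and are indexed by the balanced numberings. This gives (i).

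For $X\cup X'$, the numbering $\mu$ is balanced on $X'$ by Lemma \ref{LemComb}, (i). So the summand $\mu$ is $V_{g,\lambda}\otimes\Lambda$ as a projective representation of $\pi_1(\mbB_{m'})$. Two opers belonging to it have the same radii everywhere. Their difference thus vanishes on $X'$, and is the cotangent vector of $\mcM_{g,r}$ given by its restriction to $X$. This gives (ii).
\end{proof}

\subsection{Proofs of the main theorems}

\begin{thm}\label{ThmExp}
Let $m$ be any point of a chart of $\Mbar_{g,r}$. Then $V_{g,\lambda}\otimes\Lambda$ has exponents at $m$. They are the points of the fiber of $\Op_{\lambda,g,r}$ over $\overline m$, each repeated according to its length.
\end{thm}

\begin{proof}
First let $m=\gamma$ and $r\geq1$. By Lemma \ref{LemRadii}, (ii), the exponents are nilpotent opers on $X$ of radii $\pm(\lambda_i+\frac12)$. Radii in $\mbF_p$ are unchanged by specialization. So, by Lemma \ref{LemRadii}, (i), the radii of the specializations of these opers to $X_\infty$ run exactly once through the balanced numberings. By Lemma \ref{LemDorm}, the exponents are the dormant opers on $X$, each taken once.

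Next let $m=\gamma$ and $r=0$. Add a marked point of color $0$. The dormant opers on $X$ give dormant opers of radius $\pm\frac12$ on the pointed curve. They give all of them, as the numbers of balanced numberings agree. In suitable charts, the forgetful map is a coordinate projection of polydiscs. So this case follows from the previous one and (Q3).

For arbitrary $m$, apply Proposition \ref{PropSp}. Since $\Op_{\lambda,g,r}$ is finite and flat over $\Mbar_{g,r}$, the number of dormant opers on $X$ that specialize to a given one is the length of the fiber there.
\end{proof}

This proves Theorem \ref{ThB}.

\begin{thm}\label{ThmLines}
There is a unique way to label the eigenlines of $\pi_1(\mbB_\gamma)$ in $V_{g,\lambda}\otimes\Lambda$ by the dormant opers $P$ on $X$ so that the character of $\mr{Hom}(L_{P'},L_P)$ is $\chi_{P-P'}$. These lines are defined over $\mbF_\mfl$, and both assertions of Theorem \ref{ThA} hold.
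\end{thm}

\begin{proof}
Existence is Theorem \ref{ThmExp} at $\gamma$. Two labelings differ by a translation that preserves the set of dormant opers. Suppose that this translation is $P-P'\neq0$. Then the specializations of $P$ and $P'$ to $X_\infty$ have different radii at some node $e$. The set of values of $\rho_e^2$ would be stable under a nonzero translation of $\mbF_p$. This is absurd, because that set is nonempty and does not contain $0$. So the labeling is unique.

The character $\chi$ takes values in $\mbF_\mfl$, so uniqueness shows that each $L_P$ is defined over $\mbF_\mfl$. Together with \eqref{EqTransport}, uniqueness also gives
\[
\sigma(L_P)=L_{\sigma(P)}\qquad(\sigma\in D).
\]
In particular, $I$ fixes every $L_P$. Conversely, a line fixed by $I$ is fixed by $\pi_1(\mbB_\gamma)$, and so is one of the $L_P$. This proves Theorem \ref{ThA}, (i).

The irreducible components of the special fiber of $\Mbar_{\lambda,g,r}(\mfl)$ correspond to the $D$-orbits of lines. The cover is generically \'etale along a component exactly when $I$ acts trivially on the orbit. Hence the union of these components has the same generic fiber as $\Op_{\lambda,g,r}$. This identification is canonical, so it descends from charts to the stack.

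By Theorem \ref{ThmMoc}, (ii), the stack $\Op_{\lambda,g,r}$ is irreducible, normal and finite over $\Mbar_{g,r}$. So there is exactly one such component, and $\Op_{\lambda,g,r}$ is its normalization.
\end{proof}

\subsection{Dormant modular curves}\label{SSEx}

\begin{exa}
Let $(g,r)=(1,1)$ and $\lambda=0$. Then $V_{g,\lambda}$ is the odd part of the Weil representation of $\mr{SL}_2(\mbF_p)$, of dimension $\frac{p-1}{2}$ (cf. \cite[Theorem 1]{LW}). Inertia acts on the $p$-torsion of the generic elliptic curve through the unipotent subgroup that fixes the canonical subgroup. Its eigenlines in $V_{g,\lambda}$ are indexed by the generators of the \'etale quotient, up to sign. So the component in Theorem \ref{ThA} is the Igusa curve modulo $\pm1$, in agreement with \cite{KM}.
\end{exa}

\begin{exa}
Let $(g,r)=(0,4)$, so that the mapping class group is $\Gamma(2)/\{\pm1\}$. Let $\Gamma\subseteq\Gamma(2)$ be the stabilizer of one of the lines $L_P$, and let $X_\Gamma$ be the corresponding complete modular curve. By Theorem \ref{ThA}, the dormant modular curve $\Op_{\lambda,0,4}$ is the normalization of a component of a normal model of $X_\Gamma$ at $p$.

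If this component has positive genus, it appears in every semistable model. Hence the Jacobian of $\Op_{\lambda,0,4}$ is an isogeny factor of the abelian part of the semistable reduction of $\mr{Jac}(X_\Gamma)$. This holds for every choice of $\mfl$.
\end{exa}

\end{document}
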